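# SECOND CLASS PARTICLES BEYOND NEAREST-NEIGHBOR EXCLUSION

Claude

*Autonomous unpublished manuscript*

We consider one-dimensional exclusion processes whose jump kernel has nonzero mean and either finite range or, more generally, an exponential moment. We prove that a second class particle has an almost sure asymptotic speed for every initial configuration with densities at $-\infty$ and $+\infty$. In the rarefaction fan of a product measure the speed is uniformly distributed, and we bound the rate of convergence. No percolation representation or exact formula is used. The main tool is a large deviation bound for the second class particle in equilibrium, obtained from a weighted $L^2$ estimate.

**1. Introduction.** Ferrari and Kipnis [12] showed that, in the totally asymmetric nearest-neighbor exclusion process, the speed of a second class particle placed at the tip of a rarefaction fan converges in law to a uniform variable. Almost sure convergence is due to Mountford and Guiol [21]. For the step configuration it was also proved by Ferrari and Pimentel ([14], Theorem 2), who identified the trajectory with a competition interface in last-passage percolation. This identification later gave the strong law for general configurations with asymptotic densities [13] and the law of the limit [6]. On the percolation side, the interface has a direction for general weights under a differentiability hypothesis on the shape [15], which has recently been verified under moment assumptions [16].

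Less is known on the particle side. For nearest-neighbor jumps in both directions, the limit in law was found in [11] for product measures, and recently by Bufetov and Dordzhiev [5] for arbitrary configurations producing a fan. Aggarwal, Corwin and Ghosal [1] proved almost sure convergence for the step configuration, and Drillick and Haunschmid-Sibitz [10] did the same for the stochastic six-vertex model. These two proofs use estimates from integrable probability. They also compare one second class particle with a cloud of them, in the spirit of Rezakhanlou [25]. Neither ingredient is available for a general jump kernel.

We prove the strong law for every kernel with nonzero mean and an exponential moment, and for every configuration with asymptotic densities, whether it produces a fan, a shock or a constant profile (Theorem 1). For product measures the speed in the fan is uniform (Theorem 2). To our knowledge, almost sure convergence in the fan was not known for any kernel beyond nearest neighbors, nor for general configurations in the partially asymmetric nearest-neighbor case.

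We first show that in equilibrium a second class particle leaves its characteristic with exponentially small probability (Theorem 3). We use the method of exponential weights of Davies [9], applied to symmetric exclusion by Landim [18], in the orthogonal basis familiar from resolvent estimates [19]. The new point is to weight a basis element by its leftmost site. The bound is strong enough to be transferred, by an entropy argument, to any configuration with a nearly flat density profile and any position of the second class particle. Flatness comes from a quantitative form of the hydrodynamic limit [3, 24]. The errors are then summed along a sequence of times, as in [1, 21].

Section 2 contains the model and the results, and derives the strong law from two propositions. Section 3 treats the equilibrium process. The two propositions are proved in Sections 4 and 5.

**2. Simple exclusion and the strong law.** Let $p:\mathbb Z\to[0,\infty)$ with $p(0)=0$. We assume throughout that the support of $p$ generates the group $\mathbb Z$ (otherwise the process splits into independent copies on sublattices) and that

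$$\sum_z e^{3\kappa_0|z|}p(z)<\infty\ \text{ for some }\kappa_0\in(0,1],\qquad m:=\sum_z zp(z)\neq0. \tag{1}$$

The exclusion process $(\eta_t,t\ge0)$ on $\{0,1\}^{\mathbb Z}$ has generator

$$Lg(\eta)=\sum_{x,y}p(y-x)\,\eta(x)(1-\eta(y))\,[g(\eta^{x,y})-g(\eta)],$$

where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged. The Bernoulli product measures $\nu_\rho$ are invariant; see [20]. We construct the process from independent Poisson processes of *arrows* $x\to y$ of rate $p(y-x)$. At an arrow, a particle at $x$ moves to $y$ if $y$ is empty. Different initial configurations are coupled by using the same arrows.

Given $\eta$, consider the two configurations obtained by setting $\eta(0)=0$ and $\eta(0)=1$. At time $t$ they differ at exactly one site $X(t)$, the position of the *second class particle*. We say that $\eta$ has densities $\lambda,\rho\in[0,1]$ if

$$\frac1n\sum_{x=1}^n\eta(-x)\to\lambda,\qquad \frac1n\sum_{x=1}^n\eta(x)\to\rho. \tag{2}$$

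Errors are measured by powers of

$$\omega(t):=\begin{cases}1/t,&\text{if $p$ has finite range},\\ \exp(-(\log t)^{1/4}),&\text{otherwise}.\end{cases}$$

THEOREM 1. *Let $\eta$ satisfy* (2). *Then*

$$U:=\lim_{t\to\infty}\frac{X(t)}t\quad\text{exists a.s.}$$

*If $m(\lambda-\rho)\le0$, then $U=m(1-\lambda-\rho)$. If $m(\lambda-\rho)>0$, then $U\in[m(1-2\lambda),m(1-2\rho)]$, and a.s. on the event that $U$ is interior to this interval,*

$$X(t)=Ut+O(t\,\omega(t)^\gamma), \tag{3}$$

*where $\gamma>0$ depends only on $p$.*

THEOREM 2. *Let $m(\lambda-\rho)>0$ and let $\eta$ have the product law with densities $\lambda$ and $\rho$ on the left and on the right of the origin. Then $U$ is uniform on $[m(1-2\lambda),m(1-2\rho)]$, and* (3) *holds a.s.*

The case $p(z)=\mathbf 1\{z=1\}$, $\lambda=1$, $\rho=0$ is Theorem 2 of [14]. Theorem 2 also extends the speed process of [1, 2] to all our kernels with $m>0$. Start with a particle of class $n$ at each site $n$, lower classes having priority. Each of them is a second class particle for a step configuration. Hence a.s. all of them have asymptotic speeds, each uniform on $[-m,m]$.

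The equilibrium estimate behind these results is the following.

THEOREM 3. *Let $\eta$ have law $\nu_\rho$, $0<\rho<1$, and put $v=m(1-2\rho)$. There are $c,C>0$ depending only on $p$ such that, for all $t\ge0$, $x\in\mathbb Z$ and $\kappa\in(0,\kappa_0]$,*

$$\mathbb P(X(t)=x)\le\exp(-\kappa|x-vt|+C\kappa^{4/3}t), \tag{4}$$

*and, for all $\varepsilon\in(0,1]$,*

$$\mathbb P(|X(t)-vt|\ge\varepsilon t)\le C\varepsilon^{-3}\exp(-c\varepsilon^4t). \tag{5}$$

*Conventions.* Reflecting space and rescaling time, we assume from now on that $m=1$. Put

$$f(\rho)=\rho(1-\rho),\qquad v(\rho)=1-2\rho.$$

Unless stated otherwise, the constants $c,C>0$ and $\gamma\in(0,1]$ depend only on $p$ and may change from line to line. An event depending on $t$ holds *with overwhelming probability* (w.o.p.) if, for each $k$, it fails with probability at most $C_kt^{-k}$, uniformly in the initial configurations and densities involved. For $t\ge3$ and $0<\theta\le1$ we have $\omega(t)\ge1/t$, $\omega(t)\le2\omega(2t)$ and $\omega(t^\theta)\le\omega(t)^\theta$.

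*Finite propagation.* We fix $M\ge 2$ so large that the following two facts hold for $t\ge1$.

(P1) The total length of the jumps of a second class particle during a time $t$ has second moment at most $Ct^2$. It exceeds $Mt/2$ with probability at most $e^{-t}$.

(P2) Suppose that two systems, each on $\mathbb Z$, an interval or a cycle, have the same initial configuration and the same arrows inside $[x-Mt,x+Mt]$. Then, outside an event of probability $Ce^{-ct}$, they agree on $[x-Mt/2,x+Mt/2]$ up to time $t$. They also have the same current through $(x,x+1)$ and the same trajectory for a second class particle started at $x$.

The first fact follows by domination by a compound Poisson process with jumps $|z|$ at rate $2p(z)$. For the second, the systems agree on an interval that shrinks only when an arrow joins it to its complement. Each end moves inward by $r$ at rate at most $2\sum_{|z|\ge r}p(z)$, so (1) and the exponential Chebyshev inequality give the agreement. The remaining assertions follow from (P1) and the fact that an arrow longer than $Mt/2-1$ crosses $(x,x+1)$ before time $t$ with probability at most $Ce^{-ct}$.

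*Height function.* Define $h_t$ by $h_0(0)=0$, by

$$h_t(x-1)-h_t(x)=\eta_t(x),$$

and by requiring that $h_t(x)-h_0(x)$ be the net number of particles that have crossed $(x,x+1)$ to the right. We extend $h_t$ to $\mathbb R$ by linear interpolation. Let

$$q(t,w):=\max_{u\in[0,1]}\{tf(u)-uw\}.$$

This equals $-w$ for $w\le-t$, $(t-w)^2/4t$ for $|w|\le t$, and $0$ for $w\ge t$. For a nonincreasing $1$-Lipschitz function $h$, the Hopf–Lax evolution is

$$S_th(x):=\min_{y\in\mathbb R}\{h(y)+q(t,x-y)\}=\min_{u\in[0,1]}\{h(x-tv(u))+tu^2\}. \tag{6}$$

The two minima agree because the first is attained with $|x-y|\le t$. Let $u(t,x)$ denote any minimizer in the second. The function $S_th$ is $1$-Lipschitz, and at $x$ it is touched from above by $h(y)+q(t,\cdot-y)$ with $y=x-tv(u(t,x))$. Hence

$$(S_th)'(x)=-u(t,x)\quad\text{wherever the derivative exists}. \tag{7}$$

PROPOSITION 4. *There is $\gamma_1\in(0,1]$ such that, for every initial configuration and every $x$, w.o.p.*

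$$|h_t(x)-S_th_0(x)|\le Ct\,\omega(t)^{\gamma_1}.$$

By a union bound and the Lipschitz property, this holds simultaneously for all $x$ in any given interval of length polynomial in $t$.

PROPOSITION 5. *There is $\gamma_2>0$ with the following property. Let $\eta$ be any configuration, let $\rho\in[0,1]$ and $\ell\ge3$, and put $a=\max_{|y|\le3M\ell}|h_0(y)+\rho y|$. Then*

$$\mathbb E|X(\ell)-v(\rho)\ell|\le C\ell\,[(a/\ell)^{1/11}+\omega(\ell)^{\gamma_2}].$$

To use these propositions we need to know $S_th_0$ under (2). Put $v_-=v(\lambda)$ and $v_+=v(\rho)$ if $\lambda>\rho$, and $v_-=v_+=1-\lambda-\rho$ otherwise. In both cases $v(\rho)\le v_+$ and $v(\lambda)\ge v_-$. By (2), $h_0(t\,\cdot)/t$ converges locally uniformly to the function $H$ equal to $-\lambda y$ for $y\le0$ and to $-\rho y$ for $y\ge0$. Formula (6) gives the usual solution of the Riemann problem:

$$S_1H(w)=\begin{cases}f(\lambda)-\lambda w,&w\le v_-,\\ (1-w)^2/4,&v_-<w<v_+,\\ f(\rho)-\rho w,&w\ge v_+.\end{cases} \tag{8}$$

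LEMMA 6. *Assume* (2), *take $h=h_0$ in* (6), *and let $I$ be a compact interval. The following hold as $t\to\infty$, uniformly for $x/t\in I$.*

(i) *If $I\subset(v_+,\infty)$, then $u(t,x)\to\rho$. If $I\subset(-\infty,v_-)$, then $u(t,x)\to\lambda$.*

(ii) *If $I\subset(v_-,v_+)$, then $u(t,x)=(1-x/t)/2+O(1/t)$, with a constant depending on $\eta$ and $I$.*

PROOF. Suppose that $x/t\to w$ and $u(t,x)\to u$ along a sequence. Then $u$ is a minimizer in (6) for $S_1H(w)$. So (7) and (8) give (i).

For (ii), put $u_0=(1-x/t)/2$, $u=u(t,x)$ and $y=x-tv(u)=2t(u-u_0)$. Comparing $u$ with $u_0$ in (6) gives

$$h_0(y)+u_0y+y^2/4t\le0.$$

Since $u_0$ stays in a compact subset of $(\rho,\lambda)$, (2) implies that $h_0(y)+u_0y\to\infty$ as $|y|\to\infty$, uniformly in $u_0$. Thus $y$ is bounded. □

PROOF OF THEOREM 1. Define

$$t_0=9,\qquad \ell_k=t_k\,\omega(t_k)^{\gamma_1/2},\qquad t_{k+1}=t_k+\ell_k,\qquad\alpha_k=\ell_k/t_{k+1}.$$

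Then $\sqrt{t_k}\le\ell_k\le t_k$, $\alpha_k\to0$ and $\sum\alpha_k=\infty$. For each $\theta>0$,

$$\sum_{j\ge k}\alpha_j\,\omega(t_j)^\theta\le 2^\theta\int_{t_k}^\infty\omega(t)^\theta\frac{dt}t\le C_\theta\,\omega(t_k)^{\theta/2}. \tag{9}$$

Let $V_k=X(t_k)/t_k$, and let $\ell_kD_k$ be the conditional expectation of $X(t_{k+1})-X(t_k)$ given the past at time $t_k$. Then

$$V_{k+1}-V_k=\alpha_k(D_k-V_k)+\xi_k, \tag{10}$$

where the $\xi_k$ are martingale differences. By (P1), $\mathbb E\xi_k^2\le C\alpha_k^2\le C\alpha_k\omega(t_k)^{\gamma_1/2}$. So by (9) the series $\sum\omega(t_k)^{-\gamma_1/8}\xi_k$ converges a.s., and summation by parts gives

$$\sup_{n\ge k}\Big|\sum_{j=k}^n\xi_j\Big|=o(\omega(t_k)^{\gamma_1/8})\quad\text{a.s.} \tag{11}$$

By (P1), Proposition 4 and Borel–Cantelli, a.s. for all large $k$,

$$|V_k|\le M,\qquad\sup_{t_k\le t\le t_{k+1}}|X(t)/t-V_k|\le C\omega(t_k)^{\gamma_1/2}, \tag{12}$$

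and $|h_{t_k}-S_{t_k}h_0|\le C\ell_k\omega(t_k)^{\gamma_1/2}$ on $[-2Mt_k,2Mt_k]$. Apply Proposition 5 to the configuration seen from $X(t_k)$ at time $t_k$. Using (7), we get for all large $k$ and all $r\in[0,1]$

$$|D_k-v(r)|\le C\omega(t_k)^\gamma+C\sup_{|y-X(t_k)|\le3M\ell_k}|u(t_k,y)-r|^{1/11}. \tag{13}$$

Fix $w>v_+$. By (13) with $r=\rho$ and Lemma 6(i), we have $D_k-V_k\le-(w-v_+)/2$ for all large $k$ with $V_k\ge w$. Since $\sum\alpha_k=\infty$, (10) and (11) show that $V_k<w$ infinitely often. By (10)–(12), the heights of the excursions of $V_k$ above $w$ tend to zero. Hence $\limsup V_k\le v_+$. In the same way $\liminf V_k\ge v_-$. With (12), this proves the theorem for $\lambda\le\rho$.

Now let $\lambda>\rho$, and let $I\subset(v_-,v_+)$ be a compact interval. By (13) with $r=(1-V_k)/2$ and Lemma 6(ii), $D_k-V_k=O(\omega(t_k)^\gamma)$ for those $k$ with $V_k\in I$. So (9)–(11) give, with a smaller $\gamma$ and uniformly in $n\ge k$,

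$$V_n-V_k=O(\omega(t_k)^\gamma)\quad\text{if }V_k,\dots,V_n\in I. \tag{14}$$

Suppose that $\liminf V_k<\limsup V_k$, and take $I$ of positive length strictly between these values. The sequence crosses $I$ infinitely often with steps tending to zero, which contradicts (14). Thus $V_k$ converges, and by (12) so does $X(t)/t$. If the limit lies in $(v_-,v_+)$, take for $I$ a neighborhood of it. Then (12) and (14) give (3). □

PROOF OF THEOREM 2. Condition (2) holds a.s., so $U$ exists. We identify its law by the argument of Ferrari and Kipnis [12]. Let $\eta(0)$ have mean $\lambda$. Changing this mean to $\rho$ shifts the initial law by one site. Therefore

$$(\lambda-\rho)\,\mathbb P(X(t)=x)=\mathbb E\eta_t(x)-\mathbb E\eta_t(x+1),$$

and, summing, $(\lambda-\rho)\mathbb P(X(t)\ge x)=\mathbb E\eta_t(x)-\rho$. Sum this over $wt<x\le w't$, where $v_-<w<w'<v_+$, and divide by $t$. Proposition 4, (8) and bounded convergence give

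$$(\lambda-\rho)\int_w^{w'}\mathbb P(U>r)\,dr=\int_w^{w'}\Big(\frac{1-r}2-\rho\Big)dr.$$

So $U$ is uniform on $[v_-,v_+]$. In particular it is a.s. interior. □

**3. The second class particle in equilibrium.** In this section we prove Theorem 3. Put $\chi=\rho(1-\rho)$ and $v=v(\rho)$. The functions

$$e_A=\prod_{x\in A}\frac{\eta(x)-\rho}{\sqrt\chi},\qquad A\subset\mathbb Z\text{ finite},$$

form an orthonormal basis of $L^2(\nu_\rho)$. We write $g(A)=\langle g,e_A\rangle$, and we abbreviate $B\cup\{x\}$ to $Bx$.

Let $0<\kappa\le\kappa_0$, and let $\psi$ be a bounded $C^2$ function on $\mathbb R$ with $|\psi'|\le\kappa$ and $|\psi''|\le\kappa^2$. Define a bounded operator $W$ on mean-zero functions by

$$We_A=e^{\psi(\min A)}e_A.$$

LEMMA 7. *Let $g$ be a local function with mean zero, and put $\phi=Wg$. Then*

$$\langle W^2g,Lg\rangle+v\sum_{A\ne\varnothing}\psi'(\min A)\phi(A)^2\le C\kappa^{4/3}\|\phi\|^2. \tag{15}$$

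PROOF OF THEOREM 3. Local functions form a core for $L$ in $L^2(\nu_\rho)$ (see [20], Sections I.3 and IV.4), and $W$ is bounded. So (15) holds for all mean-zero $g$ in the domain of $L$.

Let $g_t=e^{tL}e_{\{x\}}$, and let $W_t$ be the operator associated with $\psi(\cdot+vt)$. For this weight and $g=g_t$, the left side of (15) equals $\frac12\frac d{dt}\|W_tg_t\|^2$. Hence

$$e^{\psi(vt)}g_t(\{0\})\le\|W_tg_t\|\le\exp(\psi(x)+C\kappa^{4/3}t).$$

On the other hand,

$$g_t(\{0\})=\mathbb E[\eta_t(x)\mid\eta(0)=1]-\mathbb E[\eta_t(x)\mid\eta(0)=0]=\mathbb P(X(t)=x).$$

Choose $\psi$ linear between $x$ and $vt$, with $\psi(x)-\psi(vt)=-\kappa|x-vt|$. This gives (4). Summing (4) over $|x-vt|\ge\varepsilon t$, with $\kappa$ a small multiple of $\varepsilon^3$, gives (5). □

PROOF OF LEMMA 7. Write $\sum^*$ for $\sum_{x,y}p(y-x)\sum_B$, where $B$ ranges over the finite sets containing neither $x$ nor $y$. Put $k=W^2g$ and

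$$\mathcal E=\sum\nolimits^*(\phi(By)-\phi(Bx))^2.$$

Only finitely many coefficients of $g$ are nonzero, so all sums below converge absolutely.

We first show that sets whose leftmost point is not isolated carry little mass. Let $\operatorname{gap}(A)$ be the distance between the two smallest points of $A$, with $\operatorname{gap}(A)=\infty$ if $|A|=1$. We claim that, for $r\ge1$,

$$N_r^2:=\sum_{\operatorname{gap}(A)\le r}\phi(A)^2\le Cr\|\phi\|\,\mathcal E^{1/2}. \tag{16}$$

Fix $z_0>0$ with $p(z_0)>0$. Let $TA$ be the set obtained from $A$ by moving its smallest point $z_0$ units to the left. The map $T$ is injective, and

$$\phi(A)^2=\sum_{j\ge0}[\phi(T^jA)^2-\phi(T^{j+1}A)^2].$$

A given set equals $T^jA$ for at most $r$ pairs $(A,j)$ with $\operatorname{gap}(A)\le r$. Therefore

$$N_r^2\le r\sum_{A\neq\varnothing}|\phi(A)^2-\phi(TA)^2|\le2r\|\phi\|(\mathcal E/p(z_0))^{1/2},$$

which is (16).

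Next we compute $\langle k,Lg\rangle$. We have

$$\eta(x)(1-\eta(y))[g(\eta^{x,y})-g(\eta)]=\frac{\eta(x)(1-\eta(y))}{\sqrt\chi}\sum_{B\not\ni x,y}(g(By)-g(Bx))\,e_B$$

and

$$\frac{\eta(x)(1-\eta(y))}{\sqrt\chi}=\sqrt\chi+(1-\rho)e_{\{x\}}-\rho e_{\{y\}}-\sqrt\chi\,e_{\{x,y\}}.$$

It follows that $\langle k,Lg\rangle=I_1+I_2+I_3$, where

$$\begin{aligned}
I_1&=-\tfrac12\sum\nolimits^*(g(By)-g(Bx))(k(By)-k(Bx)),\\
I_2&=\tfrac v2\sum\nolimits^*(g(By)-g(Bx))(k(By)+k(Bx)),\\
I_3&=\sqrt\chi\sum\nolimits^*(g(By)-g(Bx))(k(B)-k(Bxy)).
\end{aligned}$$

For a term of $\sum^*$ put $z=y-x$ and $\delta=\psi(\min By)-\psi(\min Bx)$. Then $|\delta|\le\kappa|z|$, and $\delta=0$ unless $\min(x,y)$ lies to the left of all of $B$. So, for fixed $z$, a given set occurs as $Bx$ in at most $|z|+1$ terms with $\delta\ne0$. The same holds for $By$. Using (1), we get

$$I_1=-\tfrac12\mathcal E+\sum\nolimits^*(\cosh\delta-1)\phi(Bx)\phi(By)\le-\tfrac12\mathcal E+C\kappa^2\|\phi\|^2. \tag{17}$$

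Similarly,

$$I_2=\tfrac v2\sum\nolimits^*(\phi(By)^2-\phi(Bx)^2)-v\sum\nolimits^*\sinh\delta\;\phi(Bx)\phi(By).$$

The first sum vanishes, because $\sum_{x\in A,y\notin A}p(y-x)=\sum_{x\notin A,y\in A}p(y-x)$ for finite $A$. In the second sum replace $\phi(By)$ by $\phi(Bx)$. By Cauchy–Schwarz, the error is at most $C\kappa\|\phi\|\mathcal E^{1/2}$. What remains is

$$-v\sum_{A\ne\varnothing}\phi(A)^2\sum_zp(z)s(A,z),$$

where $s(A,z)$ is the sum of $\sinh\delta$ over the terms with $Bx=A$ and $y=x+z$. If $\operatorname{gap}(A)>|z|$, only $x=\min A$ contributes, and

$$s(A,z)=\sinh(\psi(x+z)-\psi(x))=z\psi'(\min A)+O(\kappa^2|z|^3e^{\kappa|z|}).$$

If $\operatorname{gap}(A)\le|z|$, we use instead $s(A,z)=z\psi'(\min A)+O(\kappa z^2e^{\kappa|z|})$ and apply (16) with $r=|z|$. Since $\sum zp(z)=1$, this yields

$$I_2+v\sum_{A\ne\varnothing}\psi'(\min A)\phi(A)^2\le C\kappa^2\|\phi\|^2+C\kappa\|\phi\|\mathcal E^{1/2}. \tag{18}$$

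For $I_3$, put $c(A,y)=\sum_{x\in A}(p(y-x)-p(x-y))$. The same sum over all $x\in\mathbb Z$ is zero. Hence, apart from the factor $\sqrt\chi$, the terms containing $k(B)$ add up to $-\sum_A\sum_{y\notin A}c(A,y)k(A)g(Ay)$. The terms containing $k(Bxy)$ add up to $\sum_A\sum_{y\notin A}c(A,y)g(A)k(Ay)$. Thus

$$I_3=2\sqrt\chi\sum_{A\ne\varnothing}\sum_{y\notin A}c(A,y)\sinh\big(\psi(\min Ay)-\psi(\min A)\big)\phi(A)\phi(Ay).$$

Only the sites $y=\min A-r$ with $r\ge1$ contribute. For these, $\operatorname{gap}(Ay)=r$ and $|c(A,y)|\le Ce^{-3\kappa_0r}$. By Cauchy–Schwarz and (16),

$$|I_3|\le C\kappa\sum_{r\ge1}re^{-2\kappa_0r}\|\phi\|N_r\le C\kappa\|\phi\|^{3/2}\mathcal E^{1/4}. \tag{19}$$

Add (17)–(19). By Young's inequality, the terms involving $\mathcal E^{1/2}$ and $\mathcal E^{1/4}$ are together at most $\frac12\mathcal E+C\kappa^{4/3}\|\phi\|^2$. This proves (15). □

**4. Height functions.** In this section we prove Proposition 4. Beyond nearest neighbors, the coupling does not preserve the order of height functions. The next lemma shows that it nearly does. It is a quantitative version of the macroscopic stability of Bramson and Mountford [4]; see [22] for infinite range and [8] for a related approximate monotonicity. The idea, taken from [4], is that opposite discrepancies risk annihilation whenever they pass each other. We prove the lemma at the end of the section.

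LEMMA 8. *Let $\eta,\eta'$ differ at no more than $3Mt$ sites. Let $d_s$ be the difference of their height functions at time $s$, with arbitrary additive constants. Then w.o.p.*

$$\max_xd_t(x)\le\max_xd_0(x)+Ct\,\omega(t)^\gamma.$$

LEMMA 9. *For every $\eta$ and $\rho\in[0,1]$, w.o.p.*

$$\min_{|y|\le Mt}(h_0(y)+\rho y)-Ct\omega(t)^\gamma\le h_t(0)-tf(\rho)\le\max_{|y|\le Mt}(h_0(y)+\rho y)+Ct\omega(t)^\gamma,$$

*where $y$ ranges over integers.*

PROOF. Let $\zeta$ have law $\nu_\rho$ and height function $\bar h$. The currents $\Gamma(x)=\bar h_t(x)-\bar h_0(x)$ have mean $tf(\rho)$ and second moment at most $Ct^2$.

Take $x=\lceil3Mt\rceil$. The difference $\Gamma(0)-\Gamma(x)$ is the change in the number of particles in $(0,x]$. By stationarity and Hoeffding's inequality, its absolute value is at most $t^{3/5}$ w.o.p. By (P2), the pair $(\Gamma(0),\Gamma(x))$ coincides w.o.p. with a pair of i.i.d. variables. By the symmetrization inequality, $\Gamma(0)$ is w.o.p. within $t^{3/5}$ of a median of these variables. The second moment bound shows that this median is within $t^{3/5}+C$ of $tf(\rho)$. Hence $|\bar h_t(0)-tf(\rho)|\le Ct^{3/5}$ w.o.p. Also $|\bar h_0(y)+\rho y|\le t^{3/5}$ for all $|y|\le Mt$ w.o.p.

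Replace $\eta$ by $\zeta$ outside $[-Mt,Mt]$. By (P2), w.o.p. this does not change $h_t(0)$. Now $h_0-\bar h_0$ is constant on each side of the window. Conditionally on $\zeta$, apply Lemma 8 to $h-\bar h$ and to $\bar h-h$. □

PROOF OF PROPOSITION 4. We compare $h$ with regular solutions of the limiting equation, as is done for monotone numerical schemes [7]. It is enough to consider $x=0$. Put $\tau=t/\lceil t^{2/5}\rceil$ and $\sigma=t^{4/5}$.

Apply Lemma 9 with duration $\tau$, from each time $s=i\tau<t$, around each site $|x|\le Mt$, and for each multiple $\rho\in[0,1]$ of $1/\lceil\tau\rceil$. W.o.p. all these inequalities hold. They then hold for every $\rho\in[0,1]$, with a larger $C$. We work on this event.

Let $\Phi$ be a $C^1$ function on $[0,t]\times\mathbb R$ whose gradient is $C/\sigma$-Lipschitz and which satisfies

$$-\partial_x\Phi\in[0,1],\qquad\partial_s\Phi=f(-\partial_x\Phi).$$

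Suppose that $h_s\le\Phi(s,\cdot)+E$ at the sites of $[x-M\tau,x+M\tau]$. Taking $\rho=-\partial_x\Phi(s,x)$, we obtain

$$h_{s+\tau}(x)\le\Phi(s+\tau,x)+E+C\tau\omega(\tau)^\gamma+C\tau^2/\sigma.$$

Iterate this $t/\tau$ times. The total error is at most $Ct\omega(\tau)^\gamma+Ct^{4/5}\le Ct\omega(t)^{\gamma_1}$ for a suitable $\gamma_1\le1/5$. Thus $h_0\le\Phi(0,\cdot)$ implies $h_t(0)\le\Phi(t,0)+Ct\omega(t)^{\gamma_1}$. Likewise, $h_0\ge\Phi(0,\cdot)$ implies $h_t(0)\ge\Phi(t,0)-Ct\omega(t)^{\gamma_1}$.

The gradient of $q$ at $(r,w)$ is $(f(u),-u)$, where $u$ is the point of $[0,1]$ closest to $(1-w/r)/2$. So both of the following are admissible choices of $\Phi$:

$$\Phi^+(s,y)=h_0(y_0)+q(s+\sigma,y-y_0),\qquad\Phi^-(s,y)=S_{t+\sigma}h_0(0)-q(t+\sigma-s,-y).$$

Here $y_0$ attains the first minimum in (6) for $S_th_0(0)$. Since $q(\sigma,w)\ge\max(-w,0)$, we have $\Phi^+(0,\cdot)\ge h_0$. By (6), $\Phi^-(0,\cdot)\le h_0$. Finally, $0\le\partial_rq\le1/4$ gives

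$$\Phi^+(t,0)\le S_th_0(0)+\sigma/4,\qquad \Phi^-(t,0)\ge S_th_0(0)-\sigma/4.$$

The proposition follows. □

PROOF OF LEMMA 8. Call $x$ a positive discrepancy if $\eta_s(x)>\eta'_s(x)$, and a negative one if $\eta_s(x)<\eta'_s(x)$. An arrow joining two opposite discrepancies destroys both. Any other arrow either leaves the discrepancies unchanged or moves one of them from one endpoint to the other. An arrow is *effective* if it moves or destroys a discrepancy. Its *span* is the closed interval between its endpoints.

Label the discrepancies. After each move, reassign the labels in the span so that labels of the same sign keep their order. When two discrepancies are destroyed, delete their labels. Say that two opposite labels *meet* if both lie in the span of an effective arrow just before it acts. Let $N$ be the number of pairs that meet by time $t$.

The *level* of a positive label at $x$ is

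$$d_s(x-1)=d_s(+\infty)+\#\{\text{positive labels in }[x,\infty)\}-\#\{\text{negative labels in }(x,\infty)\}.$$

The term $d_s(+\infty)$ does not depend on $s$. So the level changes only when a negative label changes side relative to the given label, or when a pair straddling that label is destroyed. In both cases the negative label involved meets the given one. The total contribution of each negative label is at most $2$, since its changes of side have alternating signs.

Suppose that $\max d_t=\max d_0+K$ with $K\ge1$. Then at time $t$ there are positive labels at all the levels $\max d_0+i$, $1\le i\le K$. Their initial levels were at most $\max d_0$. Hence

$$K^2\le4N. \tag{20}$$

To bound $N$, fix a finite subset $P$ of the support of $p$ that generates $\mathbb Z$ and contains a positive element. Write $1=n_1-n_2$, where $n_1,n_2$ are sums of elements of $P$. Adding multiples of the positive element to both, we may assume $n_2\ge1$. Every $r\ge n_2^2$ is a nonnegative integer combination of $n_2$ and $n_2+1$. So for such $r$ there is a self-avoiding path from $x$ to $x+r$ with at most $Cr$ steps, all in $P$.

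Let $R$ be the larger of $n_2^2$ and the range of $p$ if the range is finite. Otherwise let $R$ be the larger of $n_2^2$ and $\lceil(\log t)^{1/4}\rceil$. An arrow is *short* if its length is at most $R$, and *long* otherwise. A pair of opposite discrepancies is *ready* if their distance lies in $(R,2R]$. We use two counts:

- $Q$ is the sum, over all short arrows at all times, of the number of ready pairs having a member in the span just before the arrow acts.
- $Q'$ is the sum of the squared lengths of the effective long arrows up to time $t$.

Two labels that meet do so in the span of a long arrow, or else are at some time within distance $R$. In the second case they were that close initially, or were brought that close by a long arrow, or were a ready pair brought that close by a short arrow. Therefore

$$N\le CRt+CQ'+Q. \tag{21}$$

For finite range, $Q'=0$. In general, effective arrows with displacement $z$ occur at rate at most $6Mtp(z)$. So $Q'$ is dominated by a compound Poisson variable with mean at most $Ct^2e^{-cR}$, each of whose cumulants is $O(t^2)$. Its central moment of order $2k$ is $O(t^{2k})$. Hence $Q'\le Ct^2e^{-cR}+t^{3/2}$ w.o.p.

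Next, suppose that the pair at $x,x+r$ is ready at time $s$. Take a path $x=x_0,\dots,x_k=x+r$ as above, with $k\le CR$. Consider the event that the arrows touching these sites during $(s,s+1]$ are exactly the sequence $x_0\to x_1,\dots,x_{k-1}\to x_k$, repeated $k$ times. Its conditional probability is at least

$$e^{-Ck}c^{k^2}/(k^2)!\ge e^{-CR^3}.$$

These arrows sort both configurations along the path. Afterward the two configurations are ordered there, so the path no longer carries discrepancies of both signs. Thus a destruction has occurred within distance $CR$ of $x$.

There are at most $3Mt$ destructions. Each of them serves in this way at most $CR^2$ pairs of sites, for a unit interval of times $s$. So the expected time integral of the number of ready pairs is at most $te^{CR^3}$. Arrows whose span contains a given site occur at a bounded rate. It follows that $\mathbb EQ\le\beta:=te^{CR^3}$, where we enlarge $C$ so that a single arrow also contributes at most $\beta$ to $Q$.

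This bound holds for all initial pairs with at most $3Mt$ discrepancies. Markov's inequality and the strong Markov property therefore give $\mathbb P(Q>3j\beta)\le2^{-j}$ for integers $j\ge1$. Since $e^{CR^3}=t^{o(1)}$, we have $Q\le t^{3/2}$ w.o.p. The lemma follows from (20) and (21). □

**5. Flat configurations.** In this section we prove Proposition 5. Fix $\rho\in[0,1]$. Say that $h$ is $(\delta,a)$*-flat* on an interval $J$ if

$$|h(y)-h(y')-\rho(y'-y)|\le\delta|y'-y|+a\qquad\text{for all }y,y'\in J.$$

We first show that the dynamics turns flatness at a large scale into flatness at a much smaller one.

LEMMA 10. *If $h_0$ is $(0,a)$-flat on $[-2s,2s]$, then w.o.p. $h_s$ is $(\sqrt{2a/s}+C\omega(s)^\gamma,\,Cs^{1/4})$-flat on $[-s,s]$.*

PROOF. Let $h$ be $(\delta,a)$-flat on $[x-r,x+r]$, and let $u=u(r,x)$ be a minimizer for $S_rh(x)$. If $|u-\rho|>\delta$, let $u_1$ be the one of $\rho\pm\delta$ that lies between $\rho$ and $u$. Comparing $u$ with $u_1$ in (6) gives

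$$0\ge-2ru_1(u-u_1)-a+r(u^2-u_1^2)=r(u-u_1)^2-a.$$

So in all cases $|u-\rho|\le\delta+\sqrt{a/r}$.

Combine this with (7) and Proposition 4. Suppose that at some time the height function is $(\delta,a)$-flat on $J\subset[-2s,2s]$, and let $r\ge s^{1/4}$. Then w.o.p., a time $r$ later, it is $(\delta+\sqrt{a/r},\,Cr\omega(r)^{\gamma_1})$-flat on $J$ shortened by $r$ at each end.

Apply this successively with the durations $s/2,s/4,\dots,s/2^k,s/2^k$, where $s^{1/4}\le s/2^k<2s^{1/4}$. These add up to $s$. The first step increases $\delta$ by $\sqrt{2a/s}$. Each of the other $k\le C\log s$ steps increases it by at most $C\omega(s^{1/4})^{\gamma_1/2}$. □

We shall use two known inequalities. The first is the logarithmic Sobolev inequality of Yau [26]. If $\pi'$ is the uniform law on the configurations of $\{1,\dots,b\}$ with a given number of particles, and $g$ is a probability density with respect to $\pi'$, then

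$$\int g\log g\,d\pi'\le Cb^2\sum_{x=1}^{b-1}\int\big(\sqrt{g(\zeta^{x,x+1})}-\sqrt{g(\zeta)}\big)^2d\pi', \tag{22}$$

with $C$ independent of $b$ and of the number of particles. The second is the entropy inequality ([17], Appendix 1, Proposition 8.2). For probability measures $\mu,\bar\mu$ and an event $E$,

$$\mu(E)\le\frac{\operatorname{Ent}(\mu\mid\bar\mu)+\log2}{\log(1+1/\bar\mu(E))}. \tag{23}$$

PROOF OF PROPOSITION 5. Let $\gamma_2=\min(1/100,\gamma/10)$, with $\gamma$ as in Lemma 10, and put

$$\varepsilon=(a/\ell)^{1/11}+\omega(\ell)^{\gamma_2}.$$

Note that $\varepsilon\ge\ell^{-1/100}$. By (P1) we may assume that $\varepsilon$ is smaller than a constant depending on $p$. In particular $\ell$ is large. Again by (P1), it is enough to prove

$$\mathbb P(|X(\ell)-v(\rho)\ell|>C\varepsilon\ell)\le C\varepsilon. \tag{24}$$

Let $b=\lfloor\ell^{1/3}\rfloor$, and let $n\in[3M\ell,4M\ell]$ be a multiple of $b$. Restrict $\eta$ to $n$ consecutive sites centered at the origin, and close them into a cycle. On the cycle, arrows from $x$ to $x+z\pmod n$ have rate $p(z)$, and a move along such an arrow counts as a displacement $\pm z$. By (P2), it is enough to prove (24) on the cycle. Divide the cycle into blocks of $b$ sites. Let $\rho'$ be the point of $[\varepsilon^5,1-\varepsilon^5]$ closest to $\rho$.

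*Bad configurations.* Call a configuration $\zeta$ of the cycle *bad* if there is a site $y$ with the following property: a second class particle started at $y$ in $\zeta$ has, with probability greater than $\varepsilon$, a displacement at time $\ell$ that differs from $v(\rho')\ell$ by more than $\varepsilon\ell$. Let $\mathcal B$ be the set of bad configurations. By (5), (P2), Markov's inequality and a union bound over $y$,

$$\nu_{\rho'}(\mathcal B)\le Cn\varepsilon^{-4}e^{-c\varepsilon^4\ell}\le e^{-c_1\varepsilon^4\ell}, \tag{25}$$

where $c_1>0$ depends only on $p$. We shall find a time $s\le2\varepsilon\ell$ at which the process is unlikely to be in $\mathcal B$.

*Choice of the time.* The uniform law $\pi$ on all configurations of the cycle is invariant. Let $g_s$ be the density of the law of $\eta_s$ with respect to $\pi$, and put

$$\mathcal D(g)=\sum_x\int\big(\sqrt{g(\zeta^{x,x+1})}-\sqrt{g(\zeta)}\big)^2d\pi.$$

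The usual entropy production bound ([17], Appendix 1, Section 9) gives

$$\frac d{ds}\int g_s\log g_s\,d\pi\le-\frac12\sum_{x,z}p(z)\int\big(\sqrt{g_s(\zeta^{x,x+z})}-\sqrt{g_s(\zeta)}\big)^2d\pi\le-c\,\mathcal D(g_s).$$

The last step holds because the support of $p$ generates $\mathbb Z$. Indeed, the exchange of $x$ and $x+1$ is a product of a bounded number of nearby exchanges along steps in the support. The initial entropy is $n\log2$. So there is a deterministic $s\in[\varepsilon\ell,2\varepsilon\ell]$ with $\mathcal D(g_s)\le C/\varepsilon$.

Let $\mu$ be the law of $\eta_s$. Let $\bar\mu$ be the law obtained from $\mu$ by permuting the sites of each block uniformly and independently. Given the particle numbers of the blocks, $\pi$ is a product of uniform laws. Since logarithmic Sobolev inequalities tensorize, (22) gives

$$\operatorname{Ent}(\mu\mid\bar\mu)\le Cb^2\mathcal D(g_s)\le C\ell^{2/3}/\varepsilon. \tag{26}$$

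*Block densities.* Extend the initial configuration of the cycle periodically to $\mathbb Z$. Its height function is $(0,4a)$-flat on every interval of length $n$. We have

$$\sqrt{a/s}\le\varepsilon^5,\qquad\omega(s)^\gamma\le\omega(\ell)^{\gamma/2}\le\varepsilon^5,\qquad s^{1/4}/b\le C\varepsilon^5.$$

Apply Lemma 10 and (P2) around each block. We obtain $\mu(F)\ge1-\varepsilon$, where $F$ is the event that every block has density within $C\varepsilon^5$ of $\rho'$.

Under $\nu_{\rho'}$, a block contains exactly $j$ particles with probability at least

$$\frac1{b+1}\exp\Big(-b\,\frac{(j/b-\rho')^2}{\rho'(1-\rho')}\Big).$$

The laws $\bar\mu$ and $\nu_{\rho'}$ have the same conditional distribution given the particle numbers of the blocks. Hence, for $\zeta\in F$,

$$\frac{\bar\mu(\zeta)}{\nu_{\rho'}(\zeta)}\le\exp\Big(\frac nb\log(b+1)+C\varepsilon^5n\Big)\le e^{C\varepsilon^5\ell}.$$

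Since $\varepsilon$ is small, (25) now gives $\bar\mu(\mathcal B\cap F)\le e^{-c_1\varepsilon^4\ell/2}$. By (23) and (26),

$$\mu(\mathcal B)\le\varepsilon+C\ell^{-1/3}\varepsilon^{-5}\le C\varepsilon.$$

*Conclusion.* If $\eta_s\notin\mathcal B$, the displacement estimate holds for every starting site, and in particular for $X(s)$. By the Markov property,

$$\mathbb P(|X(s+\ell)-X(s)-v(\rho')\ell|>\varepsilon\ell)\le C\varepsilon.$$

By (P1), the displacements during $[0,s]$ and $[\ell,\ell+s]$ are each at most $M\varepsilon\ell$, outside an event of probability $2e^{-s}$. Finally, $|v(\rho')-v(\rho)|\le2\varepsilon^5$. This proves (24). □

**6. Final remarks.** For nearest-neighbor kernels and a deterministic configuration producing a fan, the law of $U$ is given by the formulas of [5, 6]. Theorem 1 upgrades the convergence in law of [5] to almost sure convergence. For other kernels we have identified the law only for product measures.

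It is natural to conjecture that Theorem 1, without the rate, holds whenever $\sum|z|p(z)<\infty$ and $m\ne0$. We have not proved this. With heavy tails a single long jump violates (5), and Section 5 needs an exponential bound to absorb the entropy of the configuration.

The exponent in (3) is not optimal. The expected order of $X(t)-Ut$ is $t^{2/3}$; for the integrable six-vertex model, [10] obtains the bound $t^{7/9+\varepsilon}$. Similarly, (4) confines the equilibrium second class particle to the scale $t^{3/4}$ up to logarithms, while Quastel and Valkó [23] obtain the scale $t^{2/3}$ for finite range in the sense of Laplace transforms. The corresponding sharp form of (4) would have $\kappa^{3/2}$ in place of $\kappa^{4/3}$.
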